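# Fluctuations of the random Euclidean assignment cost

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the limit law of the optimal quadratic matching cost between two independent uniform samples on the flat torus, in every dimension $d\ge2$. It is a weighted chi-square series for $d=2,3$, Gaussian with a logarithmic correction for $d=4$, and Gaussian for $d\ge5$. We also prove that for $d\ge3$ the optimal matching converges locally to a deterministic function of two Poisson processes.

## 1. Introduction

Let $x_1,\dots,x_n,y_1,\dots,y_n$ be independent uniform points of $\mathbb R^d/\mathbb Z^d$, and let
$$C_n=\min_{\pi\in S_n}\sum_{i=1}^n|x_i-y_{\pi(i)}|^2 .$$
This is the random Euclidean assignment problem. Equivalently, $C_n/n$ is the two-sample statistic $W_2^2$ under the null hypothesis.

### Previous results

The mean of $C_n$ has order $\log n$ for $d=2$ and $n^{1-2/d}$ for $d\ge3$ [1, 2, 12]. The central limit theorem of del Barrio and Loubes [3] degenerates when both samples have the same law. Finding null limit laws for $d\ge2$ is posed as an open problem in [4].

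The *one-sample* problem on the torus, in which a sample is transported to Lebesgue measure, was solved recently. The paper [9] gives the variance asymptotics and limit laws for $d=2,3,4$. For $d\ge5$, the paper [10] gives the order of the variance and asymptotic normality after division by the standard deviation. Central limit theorems are also known for assignment with independent costs (Mordant [21]) and for one-colour matching in the plane (Su [23]).

For two samples, the Poincaré inequality gives $\operatorname{Var}C_n=O(\mathbb EC_n)$; see [8] and its references. To my knowledge, neither the order of the variance nor a limit law was known for any $d\ge2$. The extra difficulty is that assignment is a degenerate linear program. Its dual potentials are not unique, and near-optimal matchings might differ along long alternating paths.

### New results

**Theorem 1.** As $n\to\infty$, the following limits hold in distribution, with convergence of variances.

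(a) If $d=2,3$, then, with independent standard normal variables $Z_k$,
$$C_n-\mathbb EC_n\Rightarrow\frac1{2\pi^2}\sum_{k\in\mathbb Z^d\setminus\{0\}}\frac{Z_k^2-1}{|k|^2}.$$

(b) If $d=4$, then $(C_n-\mathbb EC_n)/\sqrt{\log n}\Rightarrow N\big(0,1/(4\pi^2)\big)$.

(c) If $d\ge5$, there is $\sigma_d\in(0,\infty)$ such that $n^{2/d-1/2}(C_n-\mathbb EC_n)\Rightarrow N(0,\sigma_d^2)$.

Part (c) rests on a structural result. Call the two samples red and blue, and dilate the torus by $n^{1/d}$. Let $\Pi$ consist of independent red and blue Poisson processes of unit intensity on $\mathbb R^d$.

**Theorem 2.** Let $d\ge3$. There is a perfect red–blue matching $\mathcal M(\Pi)$, a measurable function of $\Pi$, with the following property. Couple the dilated samples with $\Pi$ so that they agree on each bounded set with probability tending to one. Then, with probability tending to one, the optimal matching and $\mathcal M(\Pi)$ give the same partner to every point of any fixed bounded set.

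Moreover, $\mathcal M(\Pi+z)=\mathcal M(\Pi)+z$ almost surely for each $z$, and almost surely no finite rearrangement lowers the quadratic cost of $\mathcal M(\Pi)$.

Stationary locally optimal matchings for $d\ge3$ were constructed in [14] by a compactness argument, which does not make them functions of $\Pi$. For transport from Lebesgue measure to one Poisson process, the analogous construction is in [16]. The restriction $d\ge3$ is necessary by [15].

### Method

Our plan resembles the one that Hirsch, Nam, Otto and Svane [13] use for spectral statistics of spatial networks. One approximates a nonlocal statistic by polynomial or local statistics, bounds the variance of the error at volume order by a Poincaré inequality, and transfers the limit law.

Our polynomial is the linearized cost of [7, 2]. The usual Poincaré inequality is too weak here, and Section 3 replaces it by an exact identity in a weaker norm. This proves (a) and (b). Sections 4–6 prove locality by perturbing a path on which two optimizers disagree, an idea used by Newman and Stein [22] and by Krishnan and Ray [18]. The new ingredient is an approximate dual potential that hardly reacts to moving one red point. Section 7 proves (c).

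Besides textbook facts, we use three published results.

**(R1)** [1, 20, 12] For every $q\ge1$, the empirical measure $\mu_n$ of $n\ge2$ uniform points on the unit torus satisfies $\mathbb EW_q^q(\mu_n,dx)\le C_q(\kappa_nn^{-1/d})^q$. Here $\kappa_n=\sqrt{\log n}$ if $d=2$, and $\kappa_n=1$ if $d\ge3$.

**(R2)** (Jörgens–Calabi–Pogorelov; see [5].) A convex Alexandrov solution of $\det D^2\Phi=1$ on $\mathbb R^d$ is a quadratic polynomial.

**(R3)** (de Jong [17].) Let $W=\sum_{a<b}W_{ab}(\xi_a,\xi_b)$, where the $\xi_a$ are independent, each $W_{ab}$ has zero conditional mean given either argument, and $\mathbb EW^2=1$. If $\max_a\sum_b\mathbb EW_{ab}^2\to0$ and $\mathbb EW^4\to3$, then $W\Rightarrow N(0,1)$.

### Notation

Put $L=n^{1/d}$ and $\mathbb T=\mathbb R^d/L\mathbb Z^d$. The configuration $\omega$ consists of the dilated red points $X_i$ and blue points $Y_j$. Its optimal cost is $F=L^2C_n$. Write $\mu=\sum\delta_{X_i}$ and $\nu=\sum\delta_{Y_j}$. Objects on $\mathbb T$ are identified with their periodic lifts, and differences on $\mathbb T$ are shortest representatives.

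The optimal permutation $\pi$ is almost surely unique. Put $v_i=X_i-Y_{\pi(i)}$. The function $F$ is Lipschitz, and $\nabla_{X_i}F=-\nabla_{Y_{\pi(i)}}F=2v_i$ almost everywhere.

Let $\square_r=[-r/2,r/2)^d$. Fix a smooth, radially nonincreasing probability density $\eta$ supported in the unit ball, and put $\eta_r=r^{-d}\eta(\cdot/r)$. Constants never depend on $n$. We often use stationarity in the form $\mathbb E\sum_{X_i\in B}f_i=|B|\,\mathbb Ef_1$, for quantities $f_i\ge0$ that are unchanged by translating $\omega$ and follow relabellings.

## 2. Dual potentials

By linear programming duality there are numbers $\psi_j=\psi(Y_j)$ such that
$$\phi(x)=\min_j\big(|x-Y_j|^2-\psi_j\big)$$
satisfies $\phi(X_i)+\psi_{\pi(i)}=|v_i|^2$ for all $i$. Modulo constants, these vectors $\psi$ form a compact polytope. We take its barycentre and normalize by $\int_{\mathbb T}\phi=0$. This choice commutes with translations and relabellings. The *slack*
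$$s(x,y)=|x-y|^2-\phi(x)-\psi(y)$$
is nonnegative and vanishes on matched pairs.

The function $\Phi=(|x|^2-\phi)/2$ is convex on $\mathbb R^d$. Put $V(x)=x-\partial\Phi(x)$ and $v=\nabla\phi/2$. Then $v_i\in V(X_i)$, and $V=\{v\}$ almost everywhere. Define
$$G(x)=\sup_{z\ne x}\frac{|\phi(z)-\phi(x)|}{|z-x|}.$$
If $w\in V(z)$, then $\phi(z+h)\le\phi(z)+2w\cdot h+|h|^2$. Taking $h=-w$ gives $|w|^2\le G(x)(2|z-x|+|w|)$. Hence
$$|w|\le G(x)+\sqrt{2G(x)|z-x|}\qquad(w\in V(z)).\tag{2.1}$$
In particular $|v_i|\le G(X_i)$. We also have
$$G(z)\le C\big(G(x)+|z-x|\big).\tag{2.2}$$
Indeed, difference quotients at $z$ over distances at least $|z-x|$ are at most $3G(x)$, and (2.1) bounds the others.

Related regularity estimates appear in [11, 19]. We prove the version we need by a compactness argument in the spirit of [6].

**Proposition 3.** For every $1\le q<\infty$,
$$\mathbb EG(0)^q+\mathbb EG(X_1)^q+\mathbb EG(Y_1)^q\le C_q\kappa_n^q.$$

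*Proof.* Put $p=d+1$; we may assume $q>p$. Glue the matching to $W_q$-optimal couplings of $(dx,\mu)$ and $(\nu,dx)$. This gives a measure $\gamma$ of mass $n$ on quadruples $(x',x,y,y')$. The pair $(x,y)$ is matched, and the $x'$ and $y'$ marginals are Lebesgue measure. Let $b=|x'-x|+|y-y'|$. We prove the deterministic bound
$$\|G\|_{L^q(\mathbb T)}\le C\|b\|_{L^q(\gamma)}.\tag{2.3}$$
By (2.2), the same bound then holds in $L^q(\mu)$ and $L^q(\nu)$, and (R1) finishes the proof.

Let $M$ be the Hardy–Littlewood maximal operator, and put $\beta=\big(M\,\mathbb E_\gamma[b^p\mid x'=\cdot\,]\big)^{1/p}$. Then $\|\beta\|_q\le C\|b\|_q$.

*Step 1. For each $\varepsilon\in(0,1)$ there is $K=K(\varepsilon,d)$ such that*
$$\lambda\ge G(z)+K\beta(z)\quad\Longrightarrow\quad\operatorname{diam}V\big(B(z,\lambda/\varepsilon)\big)\le\varepsilon\lambda.\tag{2.4}$$

Otherwise take counterexamples with $\beta(z)/\lambda\to0$. Lift them to $\mathbb R^d$ and move $z$ to the origin. Divide lengths by $\lambda$, masses by $\lambda^d$, and $\phi-\phi(z)$ by $\lambda^2$. After this rescaling,
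$$|\phi(x)|\le|x|,\qquad \int_{|x'|\le r}b^p\,d\gamma\le o(1)r^d\quad\text{uniformly in }r,$$
and matched pairs satisfy $|x-y|\le1+\sqrt{2|x|}$.

If one of $x,y,y'$ lies in $B(0,r)$, then either $|x'|\le C_r$ or $b\ge|x'|/2$. Since $p>d$, summing over dyadic shells gives $\gamma(|x'|\ge1,\ b\ge|x'|/2)\to0$. Testing against compactly supported Lipschitz functions now shows that $\mu$ and $\nu$ converge vaguely to Lebesgue measure.

Along a subsequence, $\Phi\to\Phi_\infty$ locally uniformly, and the matchings converge vaguely to a measure supported on the graph of $\partial\Phi_\infty$. The bound on $|x-y|$ prevents loss of mass, so both marginals of the limit are Lebesgue measure. Almost every $y$ belongs to $\partial\Phi_\infty(x)$ for at most one $x$. Thus $|\partial\Phi_\infty(E)|=|E|$ for compact $E$.

By (R2), $\phi_\infty=|x|^2-2\Phi_\infty$ is a polynomial. It is linear because $|\phi_\infty(x)|\le|x|$. So $V$ converges locally uniformly to a constant, a contradiction.

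*Step 2.* Put $h=(x'-x)+(x-y)+(y-y')$ and $e=h-v(x')$. Apply (2.4) at $x'$ with $\lambda=G(x')+K\beta(x')+b$. Together with (2.1), this gives
$$\|e\|_q\le\varepsilon\|G\|_q+C_\varepsilon\|b\|_q,\qquad\|h\|_q\le C(\|G\|_q+\|b\|_q).\tag{2.5}$$
Define
$$\bar e(z)=\mathbb E_\gamma[e\mid x'=z],\qquad a(z)=\mathbb E_\gamma[|h|^2\mid x'=z]+\mathbb E_\gamma[|h|^2\mid y'=z].$$
For almost every $z$, set $\lambda=G(z)+K\beta(z)+\sqrt{Ma(z)}$ and $R=\lambda/\varepsilon$. By (2.4), $|v(z)-\eta_R*v(z)|\le\varepsilon\lambda$.

Let $\mathcal P$ be the orthogonal projection onto gradients of periodic functions. It is bounded on $L^q$, uniformly in $L$. For any vector field $f$, the $l$th component of $\eta_R*\mathcal Pf(z)$ equals $\int_{\mathbb T}\nabla\zeta\cdot f$, where $\zeta=\Delta^{-1}\partial_l\eta_R(\cdot-z)$ on $\mathbb T$. With $\varrho=R+|\cdot-z|$,
$$|\nabla^j\zeta|\le C\varrho^{1-d-j}\qquad(j=0,1,2).$$
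This follows from the Green function bounds if $R\le L$, and from the Fourier series if $R>L$.

We have $\mathcal Pv=v$ and $\int(\zeta(y')-\zeta(x'))\,d\gamma=0$. Hence the $l$th component of $\eta_R*(v+\mathcal P\bar e)(z)$ equals
$$\int\big[\zeta(x'-h)-\zeta(x')+\nabla\zeta(x')\cdot h\big]\,d\gamma.$$
The integrand is at most $C|h|^2(\varrho(x')^{-d-1}+\varrho(y')^{-d-1})$ in absolute value. If $|h|\le\varrho(x')/2$, this is Taylor's formula. Otherwise $\varrho(x'),\varrho(y')\le3|h|$, and we bound the three terms separately. The integral is therefore at most $C\,Ma(z)/R\le C\varepsilon\lambda$ in absolute value. We obtain
$$|v|\le C\varepsilon\big(G+K\beta+\sqrt{Ma}\big)+M(\mathcal P\bar e).$$
By (2.5), $\|v\|_q\le C\varepsilon\|G\|_q+C_\varepsilon\|b\|_q$. Morrey's inequality gives $G\le C(M|v|^p)^{1/p}$, so $\|G\|_q\le C\|v\|_q<\infty$. Choosing $\varepsilon$ small proves (2.3). ∎

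## 3. Comparison with a quadratic statistic

For $k\in\frac{2\pi}L\mathbb Z^d\setminus\{0\}$, put $e_k(x)=e^{-ik\cdot x}$ and $\rho_k=\int e_k\,d(\mu-\nu)$. All sums over $k$ omit zero. Define
$$Q=\frac1n\sum_{|k|\le1}\frac{|\rho_k|^2}{|k|^2}.$$

**Proposition 4.** $\operatorname{Var}(F-Q)\le Cn$ if $d\ge3$, and $\operatorname{Var}(F-Q)\le Cn\log^4n$ if $d=2$.

Write $f=\sum_Af_A$ for the orthogonal Hoeffding decomposition, indexed by subsets $A$ of the $2n$ variables. Define
$$\|f\|_-^2=\sum_A\frac{\mathbb E|f_A|^2}{1+|A|}.$$
Let $\mathbb E_i$ integrate out $X_i$. Suppose $H$ is invariant under relabelling each sample and under exchanging the colours. Then
$$\operatorname{Var}H=2n\sum_k\|H_k\|_-^2,\qquad H_k=\mathbb E_1[e_k(X_1)H].\tag{3.1}$$
To see this, share each $\mathbb E|H_A|^2$ equally among the variables in $A$. Then use $H-\mathbb E_1H=\sum_kH_k\,\overline{e_k(X_1)}$ to compute the share of $X_1$.

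**Lemma 5.** Let $a_1\in L^2$ be symmetric in $X_2,\dots,X_n$. Obtain $a_i$ from it by exchanging $X_1$ and $X_i$, and let $\bar a=n^{-1}\sum_ia_i$. Then
$$\|\mathbb E_1a_1\|_-^2\le2\,\mathbb E|\bar a|^2+\frac3n\mathbb E|a_1|^2.$$

*Proof.* Put $b_i=\mathbb E_ia_i$ and $\bar b=n^{-1}\sum_ib_i$. The component $(b_i)_A$ vanishes if $X_i\in A$. For all other $i$ it is the same function $b_A$. Let $t_A\le|A|/n$ be the fraction of red variables that belong to $A$. Since all $b_i$ have the same norm,
$$\|b_1\|_-^2-\|\bar b\|_-^2=\sum_A\frac{(1-t_A)-(1-t_A)^2}{1+|A|}\,\mathbb E|b_A|^2\le\frac1n\mathbb E|b_1|^2.$$
Also $(\bar a-\bar b)_A=n^{-1}\sum_{i:X_i\in A}(a_i)_A$. Cauchy–Schwarz gives $\|\bar a-\bar b\|_-^2\le n^{-1}\mathbb E|a_1|^2$. Combine the two bounds. ∎

Introduce the flux and stress measures
$$J=\sum_iv_i\delta_{X_i},\qquad\Sigma=\sum_iv_i\otimes v_i\int_0^1(1-t)\,\delta_{X_i-tv_i}\,dt.$$
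Taylor's formula along the edges gives, for smooth $\zeta$,
$$\int\nabla\zeta\cdot dJ=\int\zeta\,d(\mu-\nu)+\int\nabla^2\zeta:d\Sigma.\tag{3.2}$$
By (2.1), any edge meeting $\square_1$ has length at most $C(1+G(0))$. Thus
$$|\Sigma|(\square_1)\le C(1+G(0))^{d+2}\sup_{r\ge1}r^{-d}\mu(B(0,r)).$$
Binomial tail bounds at dyadic radii show that the supremum has bounded moments of all orders. Hence
$$\mathbb E\big[|\Sigma|(\square_1)^q\big]\le C_q\kappa_n^{q(d+2)}.\tag{3.3}$$

*Proof of Proposition 4.* Let $|k|\le1$. Integration by parts and expansion of the square give, respectively,
$$|k|^2F_k=\mathbb E_1[2\nabla e_k(X_1)\cdot v_1],\qquad|k|^2Q_k=\frac2n\mathbb E_1\rho_k.$$
Apply Lemma 5 to $a_i=2\nabla e_k(X_i)\cdot v_i-2\rho_k/n$. By (3.2), $|\bar a|\le2|k|^2|\widehat\Sigma_k|/n$, where $\widehat\Sigma_k=\int e_k\,d\Sigma$. Moreover $\mathbb E|a_1|^2\le C(|k|^2\kappa_n^2+1/n)\le C|k|^2\kappa_n^2$. Therefore
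$$\|F_k-Q_k\|_-^2\le\frac8{n^2}\mathbb E|\widehat\Sigma_k|^2+\frac{C\kappa_n^2}{n|k|^2}.\tag{3.4}$$
For $1\le r\le L$, the Fourier transform of $\mathbf 1_{\square_r}$ is at least $cr^d$ on $|k|\le1/r$. Parseval's identity for $z\mapsto\Sigma(z+\square_r)$ gives
$$\frac1{n^2}\sum_{|k|\le1/r}\mathbb E|\widehat\Sigma_k|^2\le C\operatorname{Var}\big(r^{-d}\Sigma(\square_r)\big),\tag{3.5}$$
where the variances of the entries are summed. Parseval's identity in $X_1$ gives
$$\sum_{|k|>1/r}\|F_k\|_-^2\le r^2\,\mathbb E|\nabla_{X_1}F|^2\le Cr^2\kappa_n^2.\tag{3.6}$$
Finally, $Q_k=0$ for $|k|>1$. The sum $n^{-1}\sum_{|k|\le1}|k|^{-2}$ is bounded for $d\ge3$ and is $O(\log n)$ for $d=2$. Insert (3.3)–(3.6), with $r=1$, into (3.1). ∎

**Proof of Theorem 1(a) and (b).** By Proposition 4, $L^{-2}(F-Q)$ has variance $o(1)$ for $d=2,3$ and $O(1)$ for $d=4$. So it suffices to treat $W=L^{-2}(Q-\mathbb EQ)$.

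List the $2n$ undilated points as $\xi_a$, with colour signs $\epsilon_a=\pm1$. Then
$$W=\frac1n\sum_{a\ne b}\epsilon_a\epsilon_b\,h(\xi_a-\xi_b),\qquad h(z)=\sum_{j\in\mathbb Z^d,\ 0<|j|\le L/2\pi}\frac{e^{2\pi ij\cdot z}}{4\pi^2|j|^2}.$$
Consequently
$$\mathbb EW^2=(8-4/n)\|h\|_2^2\sim\frac1{2\pi^4}\sum_{0<|j|\le L/2\pi}|j|^{-4}.$$
For $d\le3$ this series converges, so we may truncate to finitely many modes with uniformly small $L^2$ error. By the multivariate central limit theorem, the variables $|\rho_{2\pi j/L}|^2/n$ converge jointly to $Z_j^2+Z_{-j}^2$. This proves (a).

For $d=4$ we get $\mathbb EW^2\sim\pi^{-2}\log L=(\log n)/(4\pi^2)$. In the expansion of $\mathbb EW^4$, only multigraphs with no vertex of degree one contribute:

- Two disjoint double edges give $(3+o(1))(\mathbb EW^2)^2$.
- Four-cycles give $O(\sum_j|j|^{-8})=O(1)$.
- Graphs on three vertices give $O(\|h\|_2^4/n)=o(1)$, since $\|h*h\|_\infty\le\|h\|_2^2$.
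- Quadruple edges give $O(\|h\|_4^4/n^2)=o(1)$, since $\|h\|_\infty\le C\sqrt n$.

The other condition of (R3) holds by symmetry. This proves (b). ∎

**From now on $d\ge3$**, so the moments in Proposition 3 and (3.3) are bounded.

## 4. The flux vanishes at large scales

**Lemma 6.** For $1\le r\le L/10$, we have $\mathbb E|\eta_r*J(0)|\le Cr^{-1/4}$.

*Proof.* Let $B$ be a cube of side $5r$, or all of $\mathbb T$ if $r>L/20$. We test $J$ against two kinds of smooth fields supported in $B$.

First suppose $|\zeta|\le Cr$ and $|\nabla^2\zeta|\le C/r$. By (3.2),
$$\mathbb E\Big|\int\nabla\zeta\cdot dJ\Big|\le Cr^{1+d/2}+Cr^{d-1}\le Cr^{d-1/4}.$$

Next suppose $\operatorname{div}\xi=0$, $|\xi|\le C$ and $|\nabla\xi|\le C/r$. Let $F^t$ be the optimal cost after moving the red points by the flow of $\xi$ for time $t$. Condition on the blue points, the red points outside $B$, and the labels of those inside. The flow preserves this conditional law. The Poincaré inequality on a power of $B$ therefore gives
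$$\mathbb E(F^t-F)^2\le Cr^2\,\mathbb E\sum_{X_i\in B}|v_i|^2\le Cr^{d+2}.$$
Using the old permutation as a competitor gives
$$F^{\pm t}\le F\pm2t\int\xi\cdot dJ+Ct^2\sum_{X_i\in B}(1+|v_i|).$$
Hence $\mathbb E|\int\xi\cdot dJ|\le C(r^{1+d/2}/t+tr^d)$. For $t=r^{-1/4}$ this is at most $Cr^{d-1/4}$.

The function $\eta-\eta_2$ is radial with integral zero. By Newton's theorem it equals $\Delta f$, with $f$ smooth and supported in the closed ball of radius 2. For a unit vector $u$,
$$(\Delta f)u=\nabla\partial_uf+\big((\Delta f)u-\nabla\partial_uf\big),$$
and the last field is divergence-free. Rescaling, we get $\mathbb E|(\eta_r-\eta_{2r})*J(0)|\le Cr^{-1/4}$.

For $L/20<r\le L/10$, the Helmholtz decomposition of $r^d\eta_ru$ on $\mathbb T$ consists of fields of the same two kinds. This gives the lemma at these scales. Sum over dyadic scales. ∎

## 5. An insensitive approximate potential

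Fix an integer $m\ge1$ and a radius $r\ge1$, and let $n$ be large. Given $z\in\mathbb T$, choose a uniformly random set $I$ of $m$ red labels. Move those points to independent positions with density $\eta_r(\cdot-z)$, and call the result $\omega^z$. Let $\mathbf E$ average over these choices only. Define
$$\chi(z)=\frac1m\mathbf E\,F(\omega^z).$$
Let $S(z)\ge0$ be the $\mathbf E$-average of the total slack of the optimal matching of $\omega^z$. Here slack is measured with the *original* potentials $\phi,\psi$. Summing the definition of slack gives
$$\chi(z)=\frac Fm-\frac1n\sum_i\phi(X_i)+\eta_r*\phi(z)+\frac{S(z)}m.\tag{5.1}$$

We have $m\,\mathbb E\chi(Y_1)=\mathbb E[FD]$, where $D$ is the probability density
$$D=\frac1{n\binom nm}\sum_{j,\ |I|=m}\ \prod_{i\in I}n\,\eta_r(X_i-Y_j).$$
Both $\mathbb E\phi(X_1)$ and $\mathbb E(\eta_r*\phi)(Y_1)$ are bounded uniformly in $r$. Indeed, both functions have integral zero. Their difference quotients at $x$ are bounded by $G(x)$ and $\eta_r*G(x)$. Now couple $\mu$ and $\nu$ with Lebesgue measure, and apply Cauchy–Schwarz, (R1) and Proposition 3. Thus (5.1) yields
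$$\mathbb ES(Y_1)=\operatorname{Cov}(F,D)+O(m).\tag{5.2}$$

With $a=\|\eta_r\|_\infty$, we also have
$$\operatorname{Var}D\le\frac{2m^2}n\,e^{m^2a}.\tag{5.3}$$
To check this, expand $D^2$ as an average over $(j,I)$ and $(j',I')$. The probability that $|I\cap I'|=t$ is at most $(m^2/n)^t/t!$. If $j=j'$, which has probability $1/n$, the corresponding term has expectation at most $(na)^t$. If $j\ne j'$, its expectation is 1 for $t\le1$ and at most $(na)^{t-1}$ for $t\ge2$. Summing over $t$ proves (5.3).

Finally, $\psi(y)\le-\phi(y)$ for every blue point $y$, so
$$s(x,y)\ge|x-y|^2-G(x)|x-y|.\tag{5.4}$$

**Lemma 7.** Take $r=m$. The following hold for large $n$, with $C$ independent of $m$.

(i) $\mathbb ES(Y_1)\le Cm$.

(ii) On blue points, $\psi+\chi$ differs by a random constant from a covariant function $\Theta$ with $\mathbb E|\Theta(Y_1)|\le Cm$.

(iii) Almost surely, $|\nabla_{X_i}\chi(Y_j)|\le\frac2m\big(G(X_i)+\sqrt{S(Y_j)}\big)$ for all $i,j$.

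*Proof.* Since $m^2a\le C$, Proposition 4 and (5.3) give $|\operatorname{Cov}(F-Q,D)|\le Cm$. Direct computation gives
$$\operatorname{Cov}(Q,D)=\frac1n\sum_{|k|\le1}\frac{m(m-1)\widehat\eta(mk)^2-2m\widehat\eta(mk)}{|k|^2}\le Cm^{4-d}+Cm.$$
Together with (5.2), this proves (i).

For (ii), take $\Theta=\psi+\eta_m*\phi+S/m$ and use (5.1). If $y=Y_{\pi(i)}$, then $|\psi(y)+\phi(y)|\le2G(X_i)^2$ and $|\eta_m*\phi(y)-\phi(y)|\le mG(y)$. The bound follows from (i) and Proposition 3.

For (iii), suppose $i\notin I$. The slack of the edge at $X_i$ in the optimal matching of $\omega^z$ is at most the total slack. By (5.4), its length is at most $G(X_i)$ plus the square root of that total. Twice this length bounds $|\nabla_{X_i}F(\omega^z)|$. If $i\in I$, the derivative is zero. Average and apply Jensen's inequality. ∎

## 6. Locality

We *glue* systems $\omega,\omega'$ of sizes $n,n'$ on $\square_R$ as follows. Couple their pairs of red and blue counts in $\square_R$ maximally, and let $\mathcal A$ be the event that the counts agree. On $\mathcal A$, use the same independent uniform points in $\square_R$ for both systems. Given the counts, sample all other positions independently. Primes will refer to the second system.

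**Proposition 8.** Suppose $R$, $L/R$ and $L'/R$ tend to infinity. Then $\mathbb P(\mathcal A)\to1$ and
$$R^{-d}\,\mathbb E\Big[\mathbf 1_{\mathcal A}\,\#\{\text{points of }\square_R\text{ with different partners in the two systems}\}\Big]\to0.$$

*Proof.* The first claim is Poisson approximation of the binomial law. For the second, it suffices to count red points in $U=\square_{\alpha R}$, for fixed $\alpha<1$. It also suffices to prove convergence along a subsequence of any given sequence.

*Step 1. The second matching has small slack for the first potential.*

Take a smooth cutoff $\theta=\theta_0(\cdot/R)\ge0$ that equals 1 on $U$ and is supported in $\square_{(1+\alpha)R/2}$. By Proposition 3, with probability tending to one, $\mathcal A$ holds and all edges with an endpoint in $\square_R$ are shorter than $\sqrt R$. Work on this event.

Let $f=\phi'-\phi-(\phi'-\phi)(0)$ and $\widetilde G=G+G'$. Then $|f|\le CR\widetilde G(0)$ on $\square_R$. For a blue point $y$ with partners $x(y)$ and $x'(y)$,
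$$s(x'(y),y)+s'(x(y),y)=f(x'(y))-f(x(y)).$$
Multiply by $\theta(y)$, sum, and reindex by red points. Taylor's formula gives
$$\begin{aligned}\sum_{y\in U}s(x'(y),y)&\le\sum_xf(x)\big[\theta(x-v'_x)-\theta(x-v_x)\big]\\&\le\int f\nabla\theta\cdot d(J-J')+\frac{C\widetilde G(0)}R\sum_x\widetilde G(x)^2,\end{aligned}$$
where $x$ runs over the red points of $\square_R$.

The field $g=f\nabla\theta$ satisfies
$$|g|\le C\widetilde G(0),\qquad|g(z)-g(x)|\le\frac{C|z-x|}R\big(\widetilde G(0)+\widetilde G(x)\big).$$
Replacing $g$ by $\eta_r*g$, with $r=\sqrt R$, we obtain
$$\Big|\int g\cdot dJ\Big|\le C\widetilde G(0)\int_{\square_R}|\eta_r*J|+\frac{Cr}R\sum_x\big(\widetilde G(0)+\widetilde G(x)\big)\widetilde G(x).$$
The same holds for $J'$. Lemma 6 and Proposition 3 now give
$$R^{-d}\,\mathbf 1_{\mathcal A}\sum_{y\in U}s(x'(y),y)\to0\quad\text{in probability}.\tag{6.1}$$

*Step 2. An average along alternating paths is small.*

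Mark a typical red point of $\omega$ using the probability measure
$$\mathbb P^*(\cdot)=|U|^{-1}\,\mathbb E\sum_{x\in U\text{ red}}\mathbf 1\{(\omega,\omega',x)\in\cdot\,\}.$$
On $\mathcal A$, start at a red point $x\in U$. Follow its edge in $\omega'$ to a blue point, and then that point's edge in $\omega$ to a red point $\tau x$. Call this step *genuine* if both new points lie in $U$. On $\mathcal A^c$, no step is genuine.

By stationarity, the expected number of edges with exactly one endpoint in $U$ is $O(R^{d-1})$. So the step from the marked point is genuine with probability $1-o(1)$. Genuine steps define an injection. Extend it measurably to a permutation $\tau$ of the red points in $U$.

Put $x_t=\tau^tx$, and let $y_t$ be the partner of $x_t$ in $\omega$. Under $\mathbb P^*$, the sequence $(\omega,\omega',x_t)_{t\in\mathbb Z}$ is stationary. Let $\mathcal G_T$ be the event that the steps from $x_t$ are genuine for all $|t|\le T$. For fixed $T$, $\mathbb P^*(\mathcal G_T)\to1$.

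For a function $f$ on blue points, write
$$\Delta_Tf=\frac1T\sum_{t=1}^T\big(f(y_t)-f(y_{1-t})\big).$$
Fix $m$, take $\chi$ from Lemma 7, and define
$$\Lambda=\sum_{|t|<T}\Big(1-\frac{|t|}T\Big)\big(|x_t-y_{t+1}|^2-|x_t-y_t|^2\big)+\Delta_T\chi.\tag{6.2}$$
The difference of squares equals $s(x_t,y_{t+1})+\psi(y_{t+1})-\psi(y_t)$. Telescoping gives
$$\Lambda=\sum_{|t|<T}\Big(1-\frac{|t|}T\Big)s(x_t,y_{t+1})+\Delta_T\Theta.$$
For fixed $T$, the sum of slacks tends to zero in $\mathbb P^*$-probability, by (6.1) and stationarity.

The stationary sequences $(\Theta(y_t))_t$ are bounded in $L^1$ by Lemma 7(ii). Pass to a subsequence along which they converge in law for every $m$. Each limit is stationary and integrable. By Birkhoff's theorem, its forward and backward averages have the same limit. Therefore, for every $m$ and every $\varepsilon>0$,
$$\lim_{T\to\infty}\limsup_{R\to\infty}\mathbb P^*(|\Lambda|>\varepsilon)=0.\tag{6.3}$$

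*Step 3. Moving the marked point.*

On $\mathcal A$, given all other points, $x$ is uniform in $U$. Move it in both systems to $\tilde x=x+\delta u$, where $0<\delta<1$ and $u$ is an independent uniform unit vector. We use the following fact repeatedly: for $0\le t\le\delta$, the law of the configuration marked at $x+tu$, restricted to $\mathcal A\cap\{x+tu\in U\}$, is dominated by $\mathbb P^*$.

As a function of the position $z$ of the marked point, each optimal cost has the form $\min_y(|z-y|^2+c_y)$. Here $y$ runs over lifted blue points, and $c_y$ is the optimal cost of matching the remaining points. So the set $K$ of positions in $U$ that give the same two partners as $x$ is convex. On $K$, both *entire* optimal matchings stay the same.

For fixed $b\ge1$,
$$\mathbb P^*(\mathcal A,\ \tilde x\notin K)\le C/b+C\delta b^{2d}+o(1).\tag{6.4}$$
Indeed, outside an event of probability $C/b+o(1)$, we have $\tilde x\in U$, and the marked edges before and after the move have length at most $b$. If a partner then changes, $x$ lies within $\delta$ of a hyperplane
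$$\{z:|z-y|^2+c_y=|z-\tilde y|^2+c_{\tilde y}\},\qquad y,\tilde y\in B(x,b+1).$$
For a given pair $y,\tilde y$, this hyperplane does not depend on $x$, and it excludes a set of positions of volume $O(\delta b^{d-1})$. The expected number of blue pairs in $\square_R$ at distance at most $2b+2$ is $O(R^db^d)$. This proves (6.4).

Let $\mathcal E=\mathcal G_T\cap\{\tilde x\in K\}$. On $\mathcal E$, the labels appearing in (6.2) stay fixed throughout the move. Let tildes denote values after the move, and put $w=y_0-y_1$. Then
$$\widetilde\Lambda-\Lambda=2\beta\delta\,w\cdot u+\big(\widetilde{\Delta_T\chi}-\Delta_T\chi\big),\qquad\beta=\sum_{|t|<T,\ x_t=x}\Big(1-\frac{|t|}T\Big)\ge1.$$
Integrate Lemma 7(iii) along the segment from $x$ to $\tilde x$. Since $\mathbb E^*S(y_t)=\mathbb ES(Y_1)\le Cm$ for every $t$,
$$\mathbb E^*\Big[\mathbf 1_{\mathcal E}\big|\widetilde{\Delta_T\chi}-\Delta_T\chi\big|\Big]\le\frac{C\delta}{\sqrt m},$$
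uniformly in $T$. It follows that
$$\mathbb P^*(|w\cdot u|>\varepsilon)\le\mathbb P^*(\mathcal E^c)+2\,\mathbb P^*(|\Lambda|>\delta\varepsilon/2)+\frac C{\varepsilon\sqrt m}.$$
Let $R\to\infty$, then $T\to\infty$, then $\delta\to0$, and finally $b,m\to\infty$. By (6.3) and (6.4), $w\cdot u\to0$ in probability. Hence $w\to0$ in probability.

On $\mathcal G_1$, the points $y_0,y_1\in U$ are the two partners of $x$. The expected number of blue points in $U$ with another blue point within distance $\varepsilon$ is at most $C\varepsilon^d|U|$. Thus $\mathbb P^*(\mathcal G_1,\ 0<|w|\le\varepsilon)\le C\varepsilon^d$. We conclude that $\mathbb P^*(w\ne0)\to0$. ∎

**Proof of Theorem 2.** For a ball $B$, let $E_B$ be the set of matching edges with an endpoint in $B$. Averaging Proposition 8 over $z\in\square_{R/2}$ gives a $z$ for which $E_{z+B}$ agrees in the two glued systems with probability tending to one.

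Given $\mathcal A$ and the common configuration in $\square_R$, the systems are independent. So with probability tending to one, both edge sets equal one function of that configuration, namely the conditionally most likely value of the first.

Translating by $-z$, we obtain the following. For every $B$ and $\varepsilon$ there are $R$ and $n_0$ such that, for all $n,n'\ge n_0$, a single function of the configuration in $\square_{2R}$ equals $E_B$ with probability at least $1-\varepsilon$ in each system.

This statement involves only the two marginal laws. Hence in any coupling as in the theorem, $\mathbb P(E_B(\omega_n)\ne E_B(\omega_{n'}))\to0$ as $n,n'\to\infty$. The limit agrees with a function of $\Pi$ up to arbitrarily small probability, so it is a function of $\Pi$. The same statement with $n=n'$ shows that this function does not depend on the coupling. Translating a coupling gives equivariance. Perfectness and optimality under finite rearrangements pass to the limit. ∎

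## 7. Proof of Theorem 1(c)

Let $d\ge5$. We must show that $(F-\mathbb EF)/\sqrt n$ has a nondegenerate Gaussian limit.

*Step 1. Low frequencies are negligible.* Since $\|Q_k\|_-^2\le8/(n|k|^4)$, the bounds (3.4) and (3.5) give
$$\sum_{|k|\le1/r}\|F_k\|_-^2\le C\operatorname{Var}\big(r^{-d}\Sigma(\square_r)\big)+Cr^{4-d}.$$
For fixed $r$, the variance on the right converges to the corresponding variance for $\mathcal M(\Pi)$. This follows from Theorem 2, (2.1) and (3.3). The limit tends to zero as $r\to\infty$ through the integers, by the mean ergodic theorem for $\Pi$. Thus
$$\lim_{r\to\infty}\limsup_n\sum_{|k|\le1/r}\|F_k\|_-^2=0.\tag{7.1}$$

*Step 2. Coarse counts are negligible.* Divide each coordinate circle into intervals of length $\ell$, except that the last has length in $[\ell,2\ell)$. Call the products of these intervals cells. Let the $\sigma$-field $\mathcal F$ record the cell of each labelled point. Conditioning on $\mathcal F$ applies the cell-averaging projection $\mathsf A$ in every variable. These projections commute with the Hoeffding decomposition.

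Let $\mathsf P_r$ project onto frequencies $|k|>1/r$. If $h$ is constant on cells and $r\le\ell$, then
$$\|\mathsf P_rh\|_2^2\le Cr^{-d}\int_{|z|\le r}\|h(\cdot+z)-h\|_2^2\,dz\le\frac{Cr}\ell\|h\|_2^2.$$
By duality, $\|\mathsf A\mathsf P_r\|^2\le Cr/\ell$. Apply (3.1) to $\mathbb E[F\mid\mathcal F]$, drop the projections in all variables except $X_1$, and split the frequencies in $X_1$ at $1/r$. Using (3.6),
$$\frac1n\operatorname{Var}\mathbb E[F\mid\mathcal F]\le C\sum_{|k|\le1/r}\|F_k\|_-^2+\frac{Cr^3}\ell.$$
By (7.1),
$$\lim_{\ell\to\infty}\limsup_n\frac1n\operatorname{Var}\mathbb E[F\mid\mathcal F]=0.\tag{7.2}$$

*Step 3. The gradient is almost local.* Let $\varepsilon>0$. We claim that for all large $R$ there is a bounded function $g$ of the configuration in $\square_R$, Lipschitz in the positions and independent of $n$, such that
$$\limsup_nR^{-d}\,\mathbb E\sum_{x\in\omega\cap\square_R}|\nabla_xF-\nabla_xg|^2\le\varepsilon.\tag{7.3}$$
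The sum includes both colours.

Fix $n'$ large in terms of $R$. Set $g(\xi)=\mathbb E[F'\mid\omega'\cap\square_R=\xi]$ if $\xi$ has at most $2R^d$ points of each colour, and $g(\xi)=0$ otherwise. On configurations of the first kind, the law of $\omega\cap\square_R$ has density at most 2 with respect to that of $\omega'\cap\square_R$, once $n$ and $n'$ are large. Hence $\mathbb E\sum_x|\nabla_xg|^4\le CR^d$. The same bound holds for $F$ and $F'$.

Glue the two systems. On $\mathcal A$, when both counts are at most $2R^d$, Jensen's inequality lets us replace $\nabla_xg$ by $\nabla_xF'$ in (7.3). The summand then vanishes unless the partners of $x$ differ. Proposition 8 and Cauchy–Schwarz make this contribution as small as we wish. The remaining event has arbitrarily small probability and is handled by the fourth-moment bounds. This proves (7.3).

*Step 4. The Gaussian limit.* Fix $\ell$ and $\varepsilon$, and take $R$ in (7.3) to be a multiple of $\ell$. Place $(\lfloor L/R\rfloor-1)^d$ disjoint blocks of side $R$ in $\mathbb T$, each a union of cells of side $\ell$. They cover all but $o(n)$ of the volume. Let $H$ be the sum of the translates of $g$ over these blocks, and put $Z=H-\mathbb E[H\mid\mathcal F]$.

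Given $\mathcal F$, the points are independent and uniform in their cells. The Poincaré inequality on this product of boxes and (7.3) give
$$\limsup_n\frac1n\mathbb E(F-\mathbb EF-Z)^2\le\limsup_n\frac1n\operatorname{Var}\mathbb E[F\mid\mathcal F]+C\ell^2\varepsilon.\tag{7.4}$$
By (7.2), choosing first $\ell$ and then $\varepsilon$ makes the right side arbitrarily small.

Given $\mathcal F$, the variable $Z$ is a sum of independent, centred, uniformly bounded block terms. The conditional variance of each term is a fixed bounded function of the cell counts in its block. The counts in any two distinct blocks converge to independent Poisson vectors. So $n^{-1}\operatorname{Var}(Z\mid\mathcal F)$ converges in $L^2$ to a constant $s^2$. Lindeberg's theorem, applied conditionally, gives $Z/\sqrt n\Rightarrow N(0,s^2)$, and also $\mathbb EZ^2/n\to s^2$.

We conclude by a standard approximation principle, as in [13]. Take a sequence of choices for which the bound in (7.4) tends to zero. By the triangle inequality in $L^2$, the corresponding numbers $s$ form a Cauchy sequence. Call its limit $\sigma_d$. Then $\operatorname{Var}F/n\to\sigma_d^2$, and testing against bounded Lipschitz functions gives $(F-\mathbb EF)/\sqrt n\Rightarrow N(0,\sigma_d^2)$.

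*Step 5. Positivity.* Use the construction of Section 5 with $r=1$ and $z=Y_1$. For a small constant $c$ and large $m$, Markov's inequality shows that with probability at least $1/2$, at most $m/2$ blue points lie within distance $cm^{1/d}$ of $Y_1$. On this event, at least $m/2$ of the moved points have edges of length at least $cm^{1/d}-1$.

By (5.4) and (2.2), an edge of length $t$ at a moved point has slack at least $t^2/2-C(1+G(Y_1))^2$. Hence $\mathbb ES(Y_1)\ge c'm^{1+2/d}-Cm$. By (5.2), we can fix $m$ so that $\operatorname{Cov}(F,D)\ge1$ for all large $n$. Then (5.3) gives
$$\operatorname{Var}F\ge\frac1{\operatorname{Var}D}\ge c''n.$$
Thus $\sigma_d>0$, and Theorem 1 is proved. ∎

## References

1. M. Ajtai, J. Komlós, G. Tusnády, On optimal matchings, *Combinatorica* 4 (1984).
2. L. Ambrosio, F. Stra, D. Trevisan, A PDE approach to a 2-dimensional matching problem, *Probab. Theory Related Fields* 173 (2019).
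3. E. del Barrio, J.-M. Loubes, Central limit theorems for empirical transportation cost in general dimension, *Ann. Probab.* 47 (2019).
4. E. del Barrio, A. González-Sanz, J.-M. Loubes, D. Rodríguez-Vítores, Distributional limit theory for optimal transport, arXiv:2505.19104.
5. L. Caffarelli, Y. Y. Li, An extension to a theorem of Jörgens, Calabi, and Pogorelov, *Comm. Pure Appl. Math.* 56 (2003).
6. L. Caffarelli, I. Peral, On $W^{1,p}$ estimates for elliptic equations in divergence form, *Comm. Pure Appl. Math.* 51 (1998).
7. S. Caracciolo, C. Lucibello, G. Parisi, G. Sicuro, Scaling hypothesis for the Euclidean bipartite matching problem, *Phys. Rev. E* 90 (2014).
8. M. D'Achille, F. Mattesini, D. Trevisan, Concentration for random Euclidean combinatorial optimization, arXiv:2602.21851.
9. *Fluctuations of the quadratic matching cost on the flat torus: dimensions two, three and four*, arXiv:2609.26597.
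10. *Fluctuations of the quadratic matching cost on the flat torus: dimensions five and higher*, arXiv:2610.14304.
11. M. Goldman, M. Huesmann, F. Otto, Quantitative linearization results for the Monge–Ampère equation, *Comm. Pure Appl. Math.* 74 (2021).
12. M. Goldman, D. Trevisan, Convergence of asymptotic costs for random Euclidean matching problems, *Probab. Math. Phys.* 2 (2021).
13. C. Hirsch, K. Nam, M. Otto, A. M. Svane, Central limit theorem for linear eigenvalue statistics of random spatial networks, arXiv preprint, November 2026.
14. A. Holroyd, S. Janson, J. Wästlund, Minimal matchings of point processes, *Probab. Theory Related Fields* 184 (2022).
15. M. Huesmann, F. Mattesini, F. Otto, There is no stationary cyclically monotone Poisson matching in 2d, *Probab. Theory Related Fields* 187 (2023).
16. M. Huesmann, K.-T. Sturm, Optimal transport from Lebesgue to Poisson, *Ann. Probab.* 41 (2013).
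17. P. de Jong, A central limit theorem for generalized quadratic forms, *Probab. Theory Related Fields* 75 (1987).
18. K. Krishnan, G. Ray, Uniqueness and CLT for the ground state of the disordered monomer-dimer model on $\mathbb Z^d$, arXiv preprint, 2024.
19. *Large-scale regularity theory for optimal $p$-transport maps and application to concentration in the matching problem*, arXiv:2611.25660.
20. M. Ledoux, On optimal matching of Gaussian samples, *Zap. Nauchn. Sem. POMI* 457 (2017).
21. G. Mordant, A central limit theorem for the random assignment problem, arXiv:2608.05123.
22. C. Newman, D. Stein, Are there incongruent ground states in 2D Edwards–Anderson spin glasses?, *Comm. Math. Phys.* 224 (2001).
23. Z.-Y. Su, A boundary comparison method for Gaussian fluctuations in planar Euclidean optimization, arXiv:2611.31241.
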